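\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem*{theoremN}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand\bC{\mathbb C}
\newcommand\bE{\mathbb E}
\newcommand\bF{\mathbb F}
\newcommand\bG{\mathbb G}
\newcommand\bZ{\mathbb Z}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cC{\mathcal C}
\newcommand\cH{\mathcal H}
\newcommand\cP{\mathcal P}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
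\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\tr}{tr}

\title{Hadamard matrices, buildings and property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct explicit complex Hadamard matrices whose spin model subfactors have infinite depth and a standard invariant with property (T). The smallest of them has order $169$, and its entries are $13$th roots of unity. We determine the standard invariants completely, in terms of Bruhat--Tits buildings. The associated quantum permutation groups have infinite Kazhdan duals, and the angle operators have a spectral gap that is uniform along the Jones tower.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper is concerned with {\it complex Hadamard matrices} and their quantum symmetries. A matrix $H\in M_N(\bC)$ is Hadamard if its entries have modulus one and its rows are pairwise orthogonal. It defines a pair of orthogonal maximal abelian subalgebras of $M_N(\bC)$ \cite{Pop83}. Iterating the basic construction on this pair gives an irreducible hyperfinite subfactor of index $N$, the {\it spin model subfactor} of $H$ \cite[\S2.11]{Jon99}. The matrix also determines a quantum subgroup $\bG_H$ of the quantum permutation group $S_N^+$, whose representation theory encodes the standard invariant of the subfactor \cite{Ban00,BaN,BBS}.

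The basic examples are the character tables of finite abelian groups, for which $\bG_H$ is the group itself. Beyond these, the problem of finding out which standard invariants occur goes back to Jones and has proved difficult. Each relative commutant is the solution space of a linear system, but the systems grow exponentially. To our knowledge, complete answers were available for two kinds of matrices, and for tensor products of these.
\begin{itemize}
\item {\it Twisted tensor products of Fourier matrices.} Their subfactors are of Bisch--Haagerup type \cite{Bur15}, and their quantum groups were studied in \cite{BB15}. The groups that appear are solvable, so the invariants are amenable.
\item {\it Matrices with minimal invariant.} Bisch and Nicoara \cite{BN} recently proved that every real Hadamard matrix of order $N\equiv4\pmod 8$, $N>4$, has Temperley--Lieb--Jones standard invariant. Montgomery \cite{Mon} had earlier shown that those of Paley type II have infinite depth.
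\end{itemize}
All of these invariants have the Haagerup property \cite{PV}. At the opposite extreme lies {\it property (T)}, introduced for standard invariants by Popa \cite{Pop99}. Infinite depth examples come from Kazhdan groups \cite{BP}, $q$-deformations \cite{PV}, totally disconnected groups \cite{AV} and triangle presentations \cite{VV}. One is led to the following case of Jones's problem, for which we do not know a printed source:
\begin{center}
{\it Can a spin model subfactor of infinite depth have property (T)?}
\end{center}
For vertex models one can insert the generators of a Kazhdan group of unitary matrices directly into the commuting square. The condition $|H_{ij}|=1$ leaves no such room in a spin model. We show that the answer is nevertheless positive (see Example \ref{ex.169} and Theorem \ref{th.T}).

\begin{theoremN}
Let $f:\bZ_{13}\to\bZ_{13}$ be the even function with $(f(0),\dots,f(6))=(0,7,3,8,11,1,9)$, and let $\omega$ be a primitive $13$th root of unity. Then
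\[
H_{(i,a),(j,b)}=\omega^{(a+b)(2i+2j+f(i-j))}\qquad(i,j,a,b\in\bZ_{13})
\]
is a Hadamard matrix of order $169$. Its spin model subfactor has infinite depth, and its standard invariant has property (T).
\end{theoremN}

This matrix belongs to an infinite family. Let $q\ge3$ be a prime power and $d\ge2$. Choose $\lambda\in\bF_{q^d}^\times$ whose norm in $\bF_q$ is different from $1$, and let $C=\bF_{q^d}^\times/\bF_q^\times$, a cyclic group of order $n=(q^d-1)/(q-1)$. We put
\begin{equation}\label{eq.H}
H(q,d,\lambda)_{(x,\eta),(y,\chi)}=(\eta\chi)\big(x^qy-\lambda xy^q\big)\qquad(x,y\in C,\ \eta,\chi\in\widehat C).
\end{equation}
For these matrices of order $n^2$ we can compute the whole standard invariant (Theorem \ref{th.main} and Corollary \ref{cor.norm}).

\begin{theoremN}
Let $K=\bF_q((\varpi))$ and $G=\{g\in GL_d(K):\det g\in\bF_q^\times\}/\bF_q^\times$. Let $X$ be the graph spanned by the vertices of two consecutive types in the Bruhat--Tits building of $PGL_d(K)$. The standard invariant of $H(q,d,\lambda)$ is the $G$-fixed subalgebra of the graph planar algebra of $X$. Its principal graph has norm $d\,q^{(d-1)/2}$.
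\end{theoremN}

Rigidity appears as soon as the building has dimension at least two (Theorem \ref{th.T} and Corollary \ref{cor.gap}).

\begin{theoremN}
Let $H=H(q,d,\lambda)$ with $d\ge3$. The discrete dual of $\bG_H$ is infinite and has property (T), and the standard invariant has property (T). Moreover, the angle operators of $H$ have a spectral gap at $1$ that is uniform in the level of the tower.
\end{theoremN}

The proof starts by observing that, after a partial Fourier transform, the magic unitary of \eqref{eq.H} is a permutation matrix. It therefore defines a bireversible automaton, and we recognize its transitions as relations in an arithmetic group acting on a product of two buildings. The intertwiners are then found by topological generation: they commute with $n$ finite cyclic groups, and these generate a dense subgroup of a vertex stabilizer in $G$. See \cite{BCF} for the use of topological generation to identify Hopf images of flat matrix models, and \cite{Nic} for intersections of Hadamard standard invariants.

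Several ingredients are due to others. The product $x^qy-\lambda xy^q$ is that of Albert's twisted fields \cite{Alb}, and \eqref{eq.H} is a generalized tensor product in the sense of Hosoya and Suzuki \cite{HS}. The division algebra and its elements of degree one are those of Cartwright and Steger \cite{CS}; see \cite{RSV} for their use at several places when $d=2$. The link between bireversible automata and lattices, including Kazhdan examples, is due to Glasner and Mozes \cite{GM}. The planar algebras that we obtain were studied by Burstein \cite{Bur10} and by Arano and Vaes \cite{AV}, and our proof of property (T) follows the latter in reducing to conjugation invariant measures. The new point is that these planar algebras come from Hadamard matrices.

Section \ref{se.prel} fixes notation and states the results that we quote. In Section \ref{se.inv} we construct the matrices and compute their invariants. Section \ref{se.T} describes $\bG_H$ by a crossed product, and derives property (T) and the spectral gap.

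\section{Preliminaries}\label{se.prel}

\subsection{Generalities}

For a compact quantum group $\bG$, let $\cA(\bG)$ be its Hopf $*$-algebra, $\varepsilon$ the counit and $\varphi$ the Haar state. The state $\varphi$ is faithful on $\cA(\bG)$. Suppose that $\bG\subset S_N^+$ has fundamental representation $u$. Then $(\id\otimes\varphi)(u^{\otimes k})$ is the orthogonal projection onto $\Fix(u^{\otimes k})$. By Tannaka--Krein duality \cite{Wor}, $\cA(\bG)$ is the universal unital $*$-algebra generated by the coefficients of a unitary matrix $u$ subject to the relations $Tu^{\otimes k}=u^{\otimes l}T$ for $T\in\Hom(u^{\otimes k},u^{\otimes l})$.

Let $H$ be a Hadamard matrix of order $N$, and let $P_{ij}\in M_N(\bC)$ be the projection onto the vector $(H_{i\ell}\overline{H_{j\ell}})_\ell$. The $P_{ij}$ form a magic unitary, and hence define a representation $\pi_H$ of $\cA(S_N^+)$. The unitary $W=\sum e_{ij}\otimes P_{ij}$ on $\bC^N\otimes\bC^N$ has coefficients
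\begin{equation}\label{eq.W}
W_{(i,\ell),(j,m)}=\tfrac1N\,H_{i\ell}\,\overline{H_{j\ell}}\,\overline{H_{im}}\,H_{jm}.
\end{equation}
It does not change when rows or columns of $H$ are multiplied by scalars of modulus one. In leg notation, we put $W^{(k)}=W_{1,k+1}W_{2,k+1}\cdots W_{k,k+1}$, with $W^{(0)}=1$.

\begin{definition}
The quantum group $\bG_H$ is the smallest quantum subgroup of $S_N^+$ such that $\pi_H$ factors through $\cA(\bG_H)$. In other words, $\cA(\bG_H)$ is the {\it Hopf image} of $\pi_H$.
\end{definition}

\begin{theorem}[{\cite[\S8]{BB10}, \cite{Ban00,BaN,BBS}}]\label{th.quoted}
Let $u$ be the fundamental representation of $\bG_H$.
\begin{enumerate}
\item[(a)] $\Hom(u^{\otimes k},u^{\otimes l})=\{T:(T\otimes1)W^{(k)}=W^{(l)}(T\otimes1)\}$.
\item[(b)] The standard invariant of the spin model subfactor is the one defined by the Q-system $\bC^N$, with its pointwise product, in $\Rep(\bG_H)$. In particular its $k$-box space is $\Fix(u^{\otimes k})$, and $\Rep(\bG_H)$ is one of its two even parts.
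\end{enumerate}
\end{theorem}

Other conventions replace $H$ by its transpose or conjugate, or the subfactor by its dual. By Remark \ref{re.conv}, this does not affect our results.

\subsection{Property (T)}

In a $*$-representation $\pi$ of $\cA(\bG)$, a vector $\xi$ is {\it invariant} if $\pi(a)\xi=\varepsilon(a)\xi$ for all $a$.

\begin{definition}[\cite{Fim,Kye}]\label{def.T}
The dual $\widehat\bG$ has {\it property (T)} if there are a finite set $Q\subset\cA(\bG)$ and $\delta>0$ with the following property. Every $*$-representation that has a unit vector $\xi$ with $\|\pi(a)\xi-\varepsilon(a)\xi\|<\delta$ for all $a\in Q$ has a non-zero invariant vector.
\end{definition}

\begin{theorem}[{\cite[\S\S5--6]{PV}}]\label{th.PV}
If $\widehat\bG$ has property (T), then so does the tensor category $\Rep(\bG)$. The standard invariant of an extremal finite index subfactor $M_0\subset M$ has property (T) if and only if the category of $M$-bimodules generated by the subfactor does.
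\end{theorem}

We also use that $SL_d(K)$ has property (T) for $d\ge3$ and every local field $K$, and that property (T) passes to quotients, finite index overgroups and lattices \cite[Chapter 1]{BHV}.

\subsection{Buildings and planar algebras}\label{ss.build}

Let $\bF=\bF_q$, $O=\bF[[\varpi]]$, $K=\bF((\varpi))$, $d\ge2$ and $n=(q^d-1)/(q-1)$. Fix an $O$-lattice $o$ in a $d$-dimensional vector space over $K$. A lattice $g\,o$ is {\it even} if $\det g\in O^\times$, and {\it odd} if $\det g\in\varpi^{-1}O^\times$.

Let $X$ be the bipartite graph in which each even lattice is joined to the odd lattices that contain it. The neighbours of an even lattice $L$ correspond to the lines of $\varpi^{-1}L/L$. Those of an odd lattice $M$ correspond to the hyperplanes of $M/\varpi M$. So $X$ is $n$-regular. It is the subgraph of the building spanned by two consecutive types, and the whole Bruhat--Tits tree when $d=2$. The group
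\[
G=\{g\in GL_d(K):\det g\in\bF^\times\}/\bF^\times
\]
acts on $X$, transitively on edges, and contains $PSL_d(K)$ with finite index. The stabilizer $U$ of $o$ is compact and open.

\begin{lemma}\label{le.X}
The graph $X$ is connected, and $G$ acts faithfully on it.
\end{lemma}
\begin{proof}
Let $L\ne L'$ be even. Choose an odd $M$ with $L\subset M\subset L+L'$, and then an even $L''$ with $M\cap L'\subset L''\subset M$. Then $L''\cap L'\supsetneq L\cap L'$, so repeating this step leads from $L$ to $L'$.

If a matrix $g$ stabilizes every even lattice, then all its conjugates under $SL_d(K)$ lie in $GL_d(O)$. Conjugating by diagonal matrices shows that $g$ is diagonal. The same applies to its conjugates by the matrices $1+e_{ij}$, so $g$ is scalar. Finally, a scalar whose $d$th power lies in $\bF$ lies in $\bF$.
\end{proof}

Paths are allowed to backtrack. Consider the pairs $(p,p')$ of paths, of lengths $2l$ and $2k$, that start at the same even vertex and end at the same vertex. Let $\cC(k,l)$ be the space of $G$-invariant functions $T(p,p')$ on these pairs. These are the morphism spaces of a C$^*$-tensor category, with composition given by the matrix product and tensor product by concatenation of paths. Its generating object is a Q-system, with product and unit
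\begin{equation}\label{eq.Q}
(L,M,L',M',L'')\mapsto n^{-1/2}\delta_{M,M'}\,(L,M,L''),\qquad (L)\mapsto n^{1/2}\sum_{M}(L,M,L).
\end{equation}
We denote by $\cP_d(q)$ the corresponding subfactor planar algebra, of index $n^2$. It is the $G$-fixed subalgebra of the graph planar algebra of $X$ with constant weights \cite{Jon00,Bur10,AV}.

\section{Twisted fields and standard invariants}\label{se.inv}

\subsection{The matrices}

From now on $q\ge3$. We write $\bE=\bF_{q^d}$ and $C=\bE^\times/\bF^\times$, and we let $\Nm:\bE\to\bF$ be the norm. Fix $\lambda\in\bE^\times$ with $\Nm(\lambda)\ne1$, which is possible because the norm is onto. The map
\[
\mu(x,y)=x^qy-\lambda xy^q
\]
is $\bF$-bilinear. It does not vanish when $xy\neq0$, since $(x/y)^{q-1}$ has norm $1$. It therefore induces a Latin square $\mu:C\times C\to C$.

Let $H=H(q,d,\lambda)$ be the matrix \eqref{eq.H}, of order $N=n^2$. Summing first over $\chi$, we find that the inner product of the rows $(x,\eta)$ and $(x',\eta')$ is
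\[
n\,\delta_{x,x'}\sum_y(\eta\overline{\eta'})(\mu(x,y))=n^2\delta_{x,x'}\delta_{\eta,\eta'} .
\]
Hence $H$ is Hadamard.

\begin{example}\label{ex.169}
Take $q=d=3$ and $\lambda=-1$. A root $\theta$ of $\theta^3=\theta+1$ has order $13$ and generates $C$. We have $\mu(\theta^i,\theta^j)=\theta^{2i+2j}(\theta^{i-j}+\theta^{j-i})$. Define $f$ by $\theta^k+\theta^{-k}=\pm\theta^{f(k)}$. Then $f$ is even, $f(3k)=3f(k)$, and direct computation gives $f(1)=7$ and $f(2)=3$. This is the matrix displayed in the introduction.
\end{example}

The goal of this section is the following result.

\begin{theorem}\label{th.main}
There are identifications $\Hom(u^{\otimes k},u^{\otimes l})\cong\cC(k,l)$ that respect composition, adjoints and tensor products, and carry the Q-system $\bC^N$ to \eqref{eq.Q}. Consequently the standard invariant of the spin model subfactor of $H$ is $\cP_d(q)$.
\end{theorem}

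We first draw a numerical consequence.

\begin{corollary}\label{cor.norm}
The dimension of the $k$-box space is the number of $U$-orbits of closed paths of length $2k$ based at $o$. The principal graph has norm $d\,q^{(d-1)/2}<n$. In particular the subfactor has infinite depth.
\end{corollary}
\begin{proof}
The first claim is the definition of $\cC(0,k)$. If $m_k$ is this dimension, the norm of the principal graph is $\lim m_k^{1/2k}$. Clearly $m_k\le\|X\|^{2k}$. The pointwise stabilizer of the ball $B$ of a given radius around $o$ has finite index $\iota$ in $U$. So $\iota\,m_k$ is at least the number of closed paths at $o$ of length $2k$ inside $B$, and $\lim m_k^{1/2k}\ge\|B\|$. As $B$ grows, $\|B\|\to\|X\|$.

The first Hecke operator on $\ell^2$ of the vertices of the building is normal, with spectrum $\{q^{(d-1)/2}\sum z_i:|z_i|=1,\ \prod z_i=1\}$; see \cite[\S2]{LSV}. It shifts types cyclically, and each of its blocks is a copy of the incidence matrix of $X$. Hence $\|X\|=d\,q^{(d-1)/2}$. This is less than $n=1+q+\dots+q^{d-1}$ by the inequality of arithmetic and geometric means, whereas finite depth would force equality.
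\end{proof}

\begin{remark}\label{re.conv}
The matrix $\overline H$ is obtained from $H$ by permuting rows and columns. Since $\mu(x,y)=-\lambda(y^qx-\lambda^{-1}yx^q)$, the transpose $H^t$ equals $H(q,d,\lambda^{-1})$ up to scalings of rows and columns. Finally, duality of lattices followed by a matrix of determinant $\varpi^{-1}$ is an automorphism of $X$ that exchanges the two parities and normalizes $G$. Thus $\cP_d(q)$ is isomorphic to its dual.
\end{remark}

To begin the proof we change basis. Let $S=C\times C$, and consider the orthonormal basis
\[
f_{(x,b)}=n^{-1/2}\sum_{\eta\in\widehat C}\eta(b)\,e_{(x,\eta)}\qquad\big((x,b)\in S\big)
\]
of $\bC^N$. We use it in both legs of $W$.

\begin{definition}\label{def.square}
A quadruple $(s,r,s',r')$ of elements $s=(x,b)$, $r=(y,a)$, $s'=(x',b')$, $r'=(y',a')$ of $S$ is a {\it square} if
\[
b=\frac{\mu(x,y)}{\mu(x,y')},\qquad a=\frac{\mu(x,y)}{\mu(x',y)},\qquad b'=\frac{\mu(x',y)}{\mu(x',y')},\qquad a'=\frac{\mu(x,y')}{\mu(x',y')} .
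\]
\end{definition}

Because $\mu$ is a Latin square, one of $s,s'$ and one of $r,r'$ can be prescribed arbitrarily, and they determine a unique square.

\begin{lemma}\label{le.perm}
For every square, $W(f_{s'}\otimes f_{r'})=f_s\otimes f_r$.
\end{lemma}
\begin{proof}
In \eqref{eq.W} take $i=(x,\eta)$, $j=(x',\eta')$, $\ell=(y,\chi)$ and $m=(y',\chi')$. The coefficient is
\[
\frac1{n^2}\;\eta\Big(\frac{\mu(x,y)}{\mu(x,y')}\Big)\,\chi\Big(\frac{\mu(x,y)}{\mu(x',y)}\Big)\,\overline{\eta'}\Big(\frac{\mu(x',y)}{\mu(x',y')}\Big)\,\overline{\chi'}\Big(\frac{\mu(x,y')}{\mu(x',y')}\Big).
\]
Multiply by $n^{-2}\,\overline\eta(b)\overline\chi(a)\eta'(b')\chi'(a')$ and sum over the four characters. The result is $1$ if $(s,r,s',r')$ is a square, and $0$ otherwise.
\end{proof}

\subsection{A division algebra}

Let $R$ be the ring of skew polynomials over $\bE$ in a variable $z$, with $za=a^qz$. The element $t=z^d$ is central, and $R$ is free of rank $d^2$ over $\bF[t]$. The algebra $D=R\otimes_{\bF[t]}\bF(t)$ is a central division algebra of degree $d$ over $\bF(t)$. For $c\in\bE$ we have
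\begin{equation}\label{eq.geom}
(1-cz)\big(1+cz+\dots+(cz)^{d-1}\big)=1-\Nm(c)\,t .
\end{equation}
For $x,y,a,b\in\bE^\times$ put
\[
\alpha_x=x^q-xz,\qquad\beta_y=\lambda y^q-yz,\qquad g(x,b)=\alpha_x^{-1}b\,\alpha_x,\qquad h(y,a)=\beta_y^{-1}a\,\beta_y .
\]
Let $\widetilde\Lambda\subset D^\times$ be the group generated by all $g(x,b)$ and $h(y,a)$, and let $\Lambda=\widetilde\Lambda/\bF^\times$. The images in $\Lambda$ depend only on the classes of the arguments in $C$, so we write them as $g(s)$ and $h(r)$ with $s,r\in S$. Let $\Gamma$ be the subgroup generated by the $g(s)$, and $\Sigma$ the subgroup generated by the $h(r)$. Both generating sets are closed under inversion.

The next identity is the link between $H$ and $D$.

\begin{lemma}\label{le.rel}
For every square, $g(s)h(r')=h(r)g(s')$. In particular $\Lambda=\Gamma\Sigma$.
\end{lemma}
\begin{proof}
For $x,y\in\bE^\times$ put $m=\mu(x,y)^{-1}$. Expanding gives
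\begin{align*}
x^{-q}(\lambda-z)\,m\,\alpha_x&=\lambda m-\big(\lambda mx^{1-q}+m^qx^{q^2-q}\big)z+m^qz^2,\\
y^{-q}(1-z)\,m\,\beta_y&=\lambda m-\big(my^{1-q}+m^q\lambda^qy^{q^2-q}\big)z+m^qz^2 .
\end{align*}
The difference of the two brackets, multiplied by $(xy)^q$, is $-m\mu(x,y)+m^q\mu(x,y)^q=0$. So the two elements are equal; call them $Z(x,y)$. Now take a square, and choose representatives in $\bE^\times$ of $x,y,x',y'$. The first expression for $Z$ gives, modulo $\bF^\times$,
\[
Z(x,y)^{-1}Z(x,y')=g(s),\qquad Z(x',y)^{-1}Z(x',y')=g(s').
\]
The second gives
\[
Z(x,y)^{-1}Z(x',y)=h(r),\qquad Z(x,y')^{-1}Z(x',y')=h(r').
\]
Both sides of the asserted relation are therefore $Z(x,y)^{-1}Z(x',y')$. Since every pair $(r,s')$ occurs in a square, we get $\Lambda=\Gamma\Sigma$.
\end{proof}

\begin{lemma}\label{le.const}
$\widetilde\Lambda\cap\bE^\times=\bF^\times$.
\end{lemma}
\begin{proof}
Embed $D$ in the skew Laurent series fields $\bE((z))$ and $\bE((z^{-1}))$. The elements that are units of both $\bE[[z]]$ and $\bE[[z^{-1}]]$ form a group. On this group the two constant terms $\gamma\mapsto\gamma(0)$ and $\gamma\mapsto\gamma(\infty)$ are homomorphisms to $\bE^\times$.

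Each $\alpha_x$ is a unit of $\bE[[z]]$, and is $z$ times a unit of $\bE[[z^{-1}]]$. Hence $\gamma=g(x,b)$ lies in the group, with $\gamma(0)=b$ and $\gamma(\infty)=z^{-1}bz=b^{1/q}$. The same holds for $h(y,a)$. So $\gamma(\infty)^q=\gamma(0)$ throughout $\widetilde\Lambda$. For $\gamma\in\bE^\times$ this says that $\gamma^q=\gamma$.
\end{proof}

\subsection{Actions on two buildings}

Put $c_1=1$ and $c_2=\lambda$. For $i=1,2$ let $\varpi_i=t-\Nm(c_i)$ and $K_i=\bF((\varpi_i))$. These are the completions of $\bF(t)$ at two distinct places. The norm of an unramified extension is onto on principal units. So there is $\zeta_i\in\bE[[\varpi_i]]$ with constant term $c_i$ and norm $t$.

Let $\bE$ act on $\bE((\varpi_i))$ by multiplication. Let $z$ act by the coefficientwise Frobenius map followed by multiplication by $\zeta_i$. This identifies $D\otimes K_i$ with $\End_{K_i}\bE((\varpi_i))$, and $R$ preserves the lattice $o_i=\bE[[\varpi_i]]$. On $o_i/\varpi_io_i=\bE$, the element $z$ acts by $v\mapsto c_iv^q$. The elements $\alpha_x$ and $\beta_y$ thus act on $v\in\bE$ as follows:
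\begin{equation}\label{eq.table}
\begin{array}{c|cc}
&\alpha_x(v)&\beta_y(v)\\ \hline
i=1& x^qv-xv^q&-\mu(v,y)\\
i=2&\mu(x,v)&\lambda(y^qv-yv^q).
\end{array}
\end{equation}

Let $X_i$ and $G_i$ be the graph and the group of \S\ref{ss.build} for the lattice $o_i$. The generators of $\widetilde\Lambda$ are conjugate to elements of $\bE^\times$, so they have determinants in $\bF^\times$. This gives homomorphisms $\Lambda\to G_i$. They are injective, since an element that becomes a scalar in $\bF^\times$ already is one in $D$. We identify $X,G,o$ with $X_1,G_1,o_1$.

The neighbours of $o_i$ are the lattices $M_{i,x}=o_i+\bF\varpi_i^{-1}x$ for $x\in C$.

\begin{lemma}\label{le.local}
The group $\Sigma$ fixes $o_1$, and $\Gamma$ fixes $o_2$. The formulas
\[
[s]_1=\big(o_1,\,M_{1,x},\,g(s)o_1\big),\qquad[r]_2=\big(o_2,\,M_{2,y},\,h(r)o_2\big),
\]
for $s=(x,b)$ and $r=(y,a)$, define bijections from $S$ onto the paths of length two starting at $o_1$ and at $o_2$. For every square,
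\[
h(r)[s']_1=[s]_1,\qquad g(s)[r']_2=[r]_2 .
\]
\end{lemma}
\begin{proof}
Consider first $i=1$. By \eqref{eq.table}, $\beta_y$ is invertible modulo $\varpi_1$. So it stabilizes $o_1$, and $h(r)$ does too.

By \eqref{eq.geom} with $c=x^{1-q}$ we have $\alpha_x^{-1}o_1\subset\varpi_1^{-1}o_1$. The kernel of $\alpha_x$ modulo $\varpi_1$ is $\bF x$, so $\alpha_x^{-1}o_1=M_{1,x}$. The group $C$ acts simply transitively on the $\bF$-hyperplanes of $\bE$. Its conjugate $\{g(x,b):b\in C\}$ therefore fixes $M_{1,x}$ and acts simply transitively on the neighbours of that vertex. This proves that $s\mapsto[s]_1$ is a bijection.

In a square we have $a\,\mu(x',y)=\mu(x,y)$ in $C$. By \eqref{eq.table}, this says that the reduction of $h(r)$ maps $\bF x'$ to $\bF x$. Thus $h(r)M_{1,x'}=M_{1,x}$. By Lemma \ref{le.rel} we also have $h(r)g(s')o_1=g(s)h(r')o_1=g(s)o_1$.

For $i=2$, exchange the roles of $\alpha_x$ and $\beta_y$. Use \eqref{eq.geom} with $c=\lambda^{-1}y^{1-q}$, and the equality $b\,\mu(x,y')=\mu(x,y)$.
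\end{proof}

For a word $\mathbf s=s_1\cdots s_k$ put $g(\mathbf s)=g(s_1)\cdots g(s_k)$. Let $[\mathbf s]_1$ be the concatenation of the paths
\[
[s_1]_1,\quad g(s_1)[s_2]_1,\quad\dots,\quad g(s_1\cdots s_{k-1})[s_k]_1 .
\]
This is a bijection from $S^k$ onto the set $\Omega_k$ of paths of length $2k$ starting at $o_1$, and $[\mathbf s]_1$ ends at $g(\mathbf s)o_1$. The same construction applies to $h$ and $X_2$. As the graphs are connected, $\Gamma$ is transitive on the even vertices of $X_1$, and $\Sigma$ is transitive on those of $X_2$.

Let $R'=R[\varpi_1^{-1},\varpi_2^{-1}]$. By \eqref{eq.geom}, the group $\widetilde\Lambda$ consists of units of $R'$.

\begin{lemma}\label{le.units}
A unit of $R'$ that stabilizes both $o_1$ and $o_2$ lies in $\bE^\times$.
\end{lemma}
\begin{proof}
By the linear independence of field automorphisms, $R/\varpi_iR\to\End_\bF(\bE)$ is injective. Write the unit as $\varpi_1^{-j_1}\varpi_2^{-j_2}w$, with $w\in R$, $j_i\ge0$ and $j_1+j_2$ minimal. If $j_i>0$, then $wo_i\subset\varpi_io_i$, so $w\in\varpi_iR$. This contradicts minimality. Hence the unit lies in $R$, and so does its inverse. Comparing degrees in $z$ finishes the proof.
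\end{proof}

\begin{proposition}\label{pr.lattice}
The group $\Gamma$ acts simply transitively on the even vertices of $X$, and $\Sigma$ is dense in $U$.
\end{proposition}
\begin{proof}
An element of $\Gamma$ that fixes $o_1$ fixes both $o_1$ and $o_2$. It is trivial by Lemmas \ref{le.units} and \ref{le.const}. This proves the first claim. Since $\Lambda=\Gamma\Sigma$, it also gives $\Lambda\cap U=\Sigma$. As $U$ is open, it remains to show that $\Lambda$ is dense in $G$.

Let $\Lambda^1$ be the group of units of $R'$ of reduced norm one. We apply the strong approximation theorem \cite{Pra} to the simply connected group $SL_1(D)$, which is non-compact over $K_2$. It states that $SL_1(D)$ is dense in the restricted product of the local groups at all places other than $\varpi_2$. Impose no condition at infinity, and impose integrality with respect to $R$ at the finite places other than $\varpi_1,\varpi_2$. We find that $\Lambda^1$ is dense in $SL_d(K_1)$.

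The group $\Lambda$ is transitive on pairs of even vertices of $X_1$ and $X_2$: move the first to $o_1$ using $\Gamma$, then the second to $o_2$ using $\Sigma$. Lemma \ref{le.units} therefore gives $\Lambda^1\subset\widetilde\Lambda\,\bE^\times$. If $J$ is the closure of $\widetilde\Lambda$ in $GL_d(K_1)$, it follows that $SL_d(K_1)\subset J\,\bE^\times$. So $J\cap SL_d(K_1)$ has finite index in $SL_d(K_1)$. The latter group has no proper subgroup of finite index, because it is infinite and its proper normal subgroups are central. Thus $J\supset SL_d(K_1)$. Finally, $\det g(x,b)=\Nm(b)$ takes every value in $\bF^\times$.
\end{proof}

\subsection{Intertwiners}

We identify $(\bC^N)^{\otimes k}$ with $\ell^2(\Omega_k)$, by sending $f_{s_1}\otimes\cdots\otimes f_{s_k}$ to $e_p$ with $p=[\mathbf s]_1$. Let $\sigma_k$ be the permutation representation of $U$ on this space. For $p\in\Omega_k$, let $\gamma_p$ be the unique element of $\Gamma$ such that $p$ ends at $\gamma_po_1$. Since $\Gamma$ fixes $o_2$, it acts on $S$ by $[\gamma\cdot r]_2=\gamma[r]_2$.

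\begin{lemma}\label{le.row}
Let $p\in\Omega_k$ and $r'\in S$. Put $r=\gamma_p\cdot r'$ and $p'=h(r)^{-1}p$. Then
\[
W^{(k)}(e_{p'}\otimes f_{r'})=e_p\otimes f_r,\qquad\gamma_p\,h(r')=h(r)\,\gamma_{p'} .
\]
\end{lemma}
\begin{proof}
Write $p=[s_1\cdots s_k]_1$ and $r_k=r'$. For $j=k,\dots,1$, let $(s_j,r_{j-1},s_j',r_j)$ be the square determined by $s_j$ and $r_j$. By Lemma \ref{le.perm}, $W^{(k)}$ maps $e_{[\mathbf s']_1}\otimes f_{r_k}$ to $e_p\otimes f_{r_0}$. By Lemma \ref{le.local} we have $g(s_j)\cdot r_j=r_{j-1}$, so $r_0=r$. Lemma \ref{le.rel} gives
\[
h(r)\,g(s_1'\cdots s_j')=g(s_1\cdots s_j)\,h(r_j)\qquad(0\le j\le k).
\]
Together with $h(r_j)[s'_{j+1}]_1=[s_{j+1}]_1$, this shows that $h(r)[\mathbf s']_1=p$. The case $j=k$ is the second formula.
\end{proof}

\begin{proposition}\label{pr.hom}
A linear map $T:\ell^2(\Omega_k)\to\ell^2(\Omega_l)$ lies in $\Hom(u^{\otimes k},u^{\otimes l})$ if and only if it is $U$-equivariant and $T(p,\tilde p)=0$ whenever $p$ and $\tilde p$ have different endpoints.
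\end{proposition}
\begin{proof}
Let $Q_k(r,r')$ be the projection onto the span of the $e_p$ with $\gamma_p\cdot r'=r$. By Lemma \ref{le.row}, the $(r,r')$ block of $W^{(k)}$ with respect to its last leg is $Q_k(r,r')\sigma_k(h(r))$. By Theorem \ref{th.quoted}(a), $T$ is an intertwiner if and only if
\begin{equation}\label{eq.int}
T\,Q_k(r,r')\,\sigma_k(h(r))=Q_l(r,r')\,\sigma_l(h(r))\,T\qquad(r,r'\in S).
\end{equation}
The two stated conditions clearly imply \eqref{eq.int}. We prove the converse in two steps.

{\bf (Step 1: equivariance)} Summing \eqref{eq.int} over $r'$ shows that $T$ commutes with the action of every $h(r)$. These elements generate a dense subgroup of $U$, by Proposition \ref{pr.lattice}. So $T$ is $U$-equivariant, and \eqref{eq.int} reduces to $TQ_k(r,r')=Q_l(r,r')T$.

{\bf (Step 2: endpoints)} Let $\mathcal S$ be the set of pairs $(p,\tilde p)$ with $T(p,\tilde p)\neq0$. By Step 1 it is $U$-invariant, and $\gamma_p$, $\gamma_{\tilde p}$ act in the same way on $S$ whenever $(p,\tilde p)\in\mathcal S$. We claim that, for all $(p,\tilde p)\in\mathcal S$, these two elements agree on every path of length $2m$ from $o_2$.

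The claim is trivial for $m=0$, and we use induction. A path of length $2m$ consists of some $[r']_2$ followed by $h(r')\rho$, where $\rho$ is a path of length $2m-2$ from $o_2$. Put $r=\gamma_p\cdot r'=\gamma_{\tilde p}\cdot r'$ and $(p',\tilde p')=h(r)^{-1}(p,\tilde p)\in\mathcal S$. By Lemma \ref{le.row} and the induction hypothesis,
\[
\gamma_ph(r')\rho=h(r)\gamma_{p'}\rho=h(r)\gamma_{\tilde p'}\rho=\gamma_{\tilde p}h(r')\rho .
\]
This proves the claim. By Lemma \ref{le.X} applied to $X_2$, we conclude that $\gamma_p=\gamma_{\tilde p}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.main}]
The group $G$ is transitive on even vertices, with stabilizer $U$. So the kernels of Proposition \ref{pr.hom} are exactly the restrictions of the elements of $\cC(k,l)$ to paths starting at $o$. Restriction is injective and respects composition and adjoints. Under our identifications, $e_p\otimes e_{p'}$ is the basis vector of the path $p$ followed by $\gamma_pp'$. Since the elements of $\cC(k,l)$ are $\Gamma$-invariant, restriction also respects tensor products.

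The product and the unit of $\bC^N$ are
\[
f_{(x,b)}f_{(x',b')}=n^{-1/2}\delta_{x,x'}f_{(x,bb')},\qquad1=n^{1/2}\sum_xf_{(x,1)} .
\]
The two odd vertices of the path $[(x,b)(x',b')]_1$ are $M_{1,x}$ and $g(x,b)M_{1,x'}$. As $g(x,b)$ fixes $M_{1,x}$, they coincide exactly when $x=x'$. In that case the path ends at $g(x,bb')o_1$. So we recover \eqref{eq.Q}, and Theorem \ref{th.quoted}(b) gives the last assertion.
\end{proof}

\section{Property (T) for Hadamard quantum groups}\label{se.T}

We keep the notation of the previous section, and prove the following.

\begin{theorem}\label{th.T}
Let $d\ge3$. Then $\widehat{\bG_H}$ is infinite and has property (T). The spin model subfactor of $H$ has infinite depth, and its standard invariant has property (T).
\end{theorem}

\subsection{A crossed product}

By Proposition \ref{pr.lattice} we have $G=\Gamma U$ and $\Gamma\cap U=\{1\}$. In particular $\Gamma$ is a cocompact lattice in $G$. For $\kappa\in U$ and $\gamma\in\Gamma$, write
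\[
\kappa\gamma=(\kappa\triangleright\gamma)(\kappa\triangleleft\gamma),\qquad\kappa\triangleright\gamma\in\Gamma,\quad\kappa\triangleleft\gamma\in U .
\]
Then $\triangleleft$ is a right action of $\Gamma$ on $U$ by homeomorphisms, which fixes $1$. The map $\kappa\mapsto\kappa\triangleright\gamma$ is locally constant, and
\begin{equation}\label{eq.cocycle}
\kappa\triangleright(\gamma_1\gamma_2)=(\kappa\triangleright\gamma_1)\big((\kappa\triangleleft\gamma_1)\triangleright\gamma_2\big).
\end{equation}
Let $C^\infty(U)$ be the algebra of locally constant functions, and let $\cB=C^\infty(U)\rtimes\Gamma$ be the algebraic crossed product. It is spanned by the elements $Fv_\gamma$, with $v_\gamma F=F(\,\cdot\triangleleft\gamma)\,v_\gamma$. This is the algebra underlying a compact bicrossed product, as in \cite{FMP,VV}. We need only its $*$-algebra structure.

\begin{proposition}\label{pr.cross}
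There is a $*$-isomorphism $\cA(\bG_H)\cong\cB$ under which $\varepsilon(Fv_\gamma)=F(1)$.
\end{proposition}
\begin{proof}
For $p,p'\in\Omega_k$ put
\[
w^{(k)}_{p,p'}=\mathbf 1_{\{\kappa\,:\,\kappa p'=p\}}\,v_{\gamma_{p'}} .
\]
The matrix $w^{(k)}$ is the product of $\sigma_k\in\End(\ell^2(\Omega_k))\otimes C^\infty(U)$ and the diagonal matrix with entries $v_{\gamma_{p'}}$. So it is unitary, and $Tw^{(k)}=w^{(l)}T$ for every $T$ as in Proposition \ref{pr.hom}.

If $\kappa p'=p$, then $\kappa\triangleright\gamma_{p'}=\gamma_p$, so that $\kappa\gamma_{p'}=\gamma_p(\kappa\triangleleft\gamma_{p'})$. This gives $w^{(k)}\otimes w^{(l)}=w^{(k+l)}$. By the universal property of $\cA(\bG_H)$, there is a $*$-homomorphism $\Phi:\cA(\bG_H)\to\cB$ that maps $u^{\otimes k}$ to $w^{(k)}$.

Define $\tau(Fv_\gamma)=\delta_{\gamma,1}\int_UF$, using the Haar probability measure of $U$. Then $(\id\otimes\tau)(w^{(k)})$ is the projection onto the $U$-invariant vectors supported on closed paths. By Proposition \ref{pr.hom}, these vectors form $\Fix(u^{\otimes k})$. Hence $\tau\circ\Phi=\varphi$, and $\Phi$ is injective because $\varphi$ is faithful.

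Since $\sum_pw^{(k)}_{p,p'}=v_{\gamma_{p'}}$, the image of $\Phi$ contains every $v_\gamma$. It then contains every function $\mathbf 1_{\{\kappa p'=p\}}$. These separate the points of $U$ by Lemma \ref{le.X}, so they generate $C^\infty(U)$. Thus $\Phi$ is onto. The character $Fv_\gamma\mapsto F(1)$ maps $w^{(1)}$ to the identity matrix, so it is the counit.
\end{proof}

\subsection{Almost invariant vectors}

Property (T) for $\Gamma$ has to be complemented by the following standard fact; compare \cite[\S4]{AV}.

\begin{lemma}\label{le.measure}
The only Borel probability measure on $G$ that is invariant under conjugation by $\Gamma$ is the point mass at $1$.
\end{lemma}
\begin{proof}
Let $\nu$ be such a measure. Average its conjugates over the invariant probability measure of $G/\Gamma$. The result $\bar\nu$ is invariant under conjugation by $G$, and $\bar\nu(\{1\})=\nu(\{1\})$.

For $i\ne j$, conjugation by a suitable diagonal element of $SL_d(K)$ multiplies the function $g\mapsto|g_{ij}|$ by a constant different from $1$. The distribution of this function under $\bar\nu$ is thus a probability measure on $[0,\infty)$ invariant under a non-trivial dilation. It must be concentrated at $0$. So $\bar\nu$-almost every $g$ is diagonal, and so are its conjugates by the matrices $1+e_{ij}$. Such a $g$ is scalar, hence trivial in $G$.
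\end{proof}

\begin{proof}[Proof of Theorem \ref{th.T}]
The algebra $\cB$ is infinite-dimensional, and the depth is infinite by Corollary \ref{cor.norm}. By Theorems \ref{th.quoted} and \ref{th.PV} and Remark \ref{re.conv}, it suffices to verify Definition \ref{def.T} for $\cB$.

As $d\ge3$, the lattice $\Gamma$ has property (T). Choose a finite set $Q_0\subset\Gamma$ and $\delta>0$ with the following property: a unitary representation $\theta$ of $\Gamma$ has a non-zero invariant vector as soon as some unit vector $\zeta$ satisfies $|\langle\theta_\gamma\zeta,\zeta\rangle-1|<\delta$ for all $\gamma\in Q_0$. Put
\[
a_{\gamma',\gamma}=\mathbf 1_{\{\kappa\,:\,\kappa\triangleright\gamma=\gamma'\}}\,v_\gamma\in\cB,\qquad Q=\{a_{\gamma,\gamma}:\gamma\in Q_0\}.
\]
Note that $\varepsilon(a_{\gamma',\gamma})=\delta_{\gamma',\gamma}$. Let $\pi$ be a $*$-representation of $\cB$ on $\cH$, with a unit vector $\xi$ such that $\|\pi(a)\xi-\xi\|<\delta$ for all $a\in Q$.

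{\bf (Step 1: a conjugation representation)} On $\ell^2(\Gamma)\otimes\cH$ define
\begin{align*}
\Pi(F)(e_\sigma\otimes\zeta)&=e_\sigma\otimes\pi\big(\kappa\mapsto F(\sigma\kappa)\big)\zeta,\\
\theta_\gamma(e_\sigma\otimes\zeta)&=\sum_{\gamma'}e_{\gamma\sigma\gamma'^{-1}}\otimes\pi(a_{\gamma',\gamma})\zeta .
\end{align*}
Here $F$ is a locally constant, compactly supported function on $G$, and the sum is finite. Since $G$ is the disjoint union of the sets $\sigma U$, the map $\Pi$ extends to a non-degenerate representation of $C_0(G)$. For fixed $\gamma$, the sets $\{\kappa:\kappa\triangleright\gamma=\gamma'\}$ partition $U$, so $\theta_\gamma$ is unitary. By \eqref{eq.cocycle}, $\theta$ is a representation of $\Gamma$. On the set where $\kappa\triangleright\gamma=\gamma'$ we have $\gamma'^{-1}\kappa\gamma=\kappa\triangleleft\gamma$, and this gives
\begin{equation}\label{eq.cov}
\theta_\gamma\,\Pi(F)\,\theta_\gamma^*=\Pi\big(g\mapsto F(\gamma^{-1}g\gamma)\big).
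\end{equation}

{\bf (Step 2: an invariant vector)} We have
\[
\langle\theta_\gamma(e_1\otimes\xi),e_1\otimes\xi\rangle=\langle\pi(a_{\gamma,\gamma})\xi,\xi\rangle,
\]
which is within $\delta$ of $1$ for $\gamma\in Q_0$. So there is a $\theta$-invariant unit vector $\psi$. By \eqref{eq.cov}, its spectral measure on $G$ is invariant under conjugation by $\Gamma$. Lemma \ref{le.measure} now gives $\Pi(F)\psi=F(1)\psi$ for all $F$.

Taking $F$ supported in $U$, we find that $\psi=e_1\otimes\psi_0$, with $\pi(F)\psi_0=F(1)\psi_0$ for all $F\in C^\infty(U)$. Since $\triangleleft$ fixes $1$, it follows that $\pi(a_{\gamma',\gamma})\psi_0=\delta_{\gamma',\gamma}\,\pi(v_\gamma)\psi_0$. Thus
\[
\psi=\theta_\gamma\psi=e_1\otimes\pi(v_\gamma)\psi_0 .
\]
So $\psi_0$ is also fixed by every $\pi(v_\gamma)$. It is therefore a non-zero invariant vector for $\pi$.
\end{proof}

\subsection{Remarks on angle operators}

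The relative commutants of a spin model are computed in practice from the {\it angle operators}
\[
T_k=(\id\otimes\tr)(W^{(k)}),
\]
where $\tr$ is the normalized trace; see \cite{Ban14,Mon,BN}. As $W^{(k)}$ is unitary, the fixed space of $T_k$ is the $k$-box space. For our matrices, the powers of $T_k$ converge at a rate that does not depend on $k$.

\begin{corollary}\label{cor.gap}
For $d\ge3$ there is $\epsilon>0$ such that the spectrum of every $T_k$ lies in $[0,1-\epsilon]\cup\{1\}$.
\end{corollary}
\begin{proof}
We use the duality between $H$ and $H^t$ from \cite{Ban14}. By \eqref{eq.W}, exchanging the two legs of $W$ gives the unitary attached to $H^t$. Let $u'$ be the fundamental magic unitary of $\bG_{H^t}$, and let $\pi_k$ be the $k$-fold tensor power of $\pi_{H^t}$, taken with the coproduct. Then $T_k=\pi_k(m)$, where $m=\frac1N\sum_iu'_{ii}$ satisfies $0\le m\le1$.

By Remark \ref{re.conv} and Theorem \ref{th.T}, the dual of $\bG_{H^t}$ has property (T). If $\langle\pi(m)\xi,\xi\rangle$ is close to $1$ for a unit vector $\xi$, then $\pi(u'_{ij})\xi$ is close to $\delta_{ij}\xi$ for all $i,j$. So $\xi$ is almost invariant under any given finite set. There is therefore $\epsilon>0$ such that $\pi(m)\le1-\epsilon$ in every representation without non-zero invariant vectors. Apply this to the orthogonal complement of the invariant vectors of $\pi_k$. On the invariant vectors, $T_k$ is the identity.
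\end{proof}

\begin{remark}
Our matrices have non-real entries, and we make no claim that $169$ is the smallest possible order. We do not know whether a {\it real} Hadamard matrix can give an infinite depth subfactor with property (T). By \cite{BN}, the order of such a matrix would have to be divisible by $8$.
\end{remark}

\end{document}
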